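\documentclass[11pt,leqno]{amsproc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{nota}[theo]{Notation}
\DeclareMathOperator{\cn}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\def\xR{\mathbf{R}}
\def\xZ{\mathbf{Z}}
\def\cF{\mathcal{F}}
\def\cL{\mathcal{L}}
\def\cT{\mathcal{T}}
\def\cN{\mathcal{N}}
\def\cB{\mathcal{B}}
\def\cP{\mathcal{P}}
\def\cS{\mathcal{S}}
\def\cZ{\mathcal{Z}}
\def\fc{\mathfrak{c}}
\def\lap{\lessapprox}
\def\one{\mathbf{1}}
\def\mez{\frac12}
\numberwithin{equation}{section}

\title[Non-uniqueness for gravity water waves]{Non-uniqueness for the three-dimensional gravity water waves system above the scaling regularity}
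\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study pure gravity water waves in three space dimensions and infinite depth. For the trace of the velocity on the free surface, the scale-invariant Sobolev index is $3/2$. Ifrim--Pineau--Tataru recently proved well-posedness for small data when $s\ge 3/2+1/12$. We show that well-posedness in the sense of Hadamard fails strictly above the scaling index. For some $s>3/2$ we construct two different classical solutions with the same initial data. Both are continuous in time and arbitrarily small at the regularity $s$, and both are strong limits of smooth solutions. No external force is used.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about the lowest regularity at which the Cauchy problem for gravity water waves is well posed. Let $d$ be the dimension of the free surface. We measure regularity by the index $s$ for which the surface is in $H^{s+\mez}$ and the trace of the velocity is in $H^s$. The scale-invariant index is $s_c=\frac{d+1}2$.

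After the works of Wu \cite{Wu} and Lannes \cite{La}, among many others, Alazard--Burq--Zuily \cite{ABZ} obtained existence and uniqueness for $s>s_c+\mez$. Nguyen \cite{Ng} proved that these solutions depend continuously on the data, and recalled that finding the optimal regularity is a central question of the local theory. The distance to $s_c$ was reduced by Strichartz estimates \cite{ABZ2,Ai} and, for $d=1$, by cubic energy estimates \cite{AIT}. The best result for $d\ge2$ is due to Ifrim--Pineau--Tataru \cite{IPT}. For small data in infinite depth, they prove well-posedness in the critical Besov space if $d\ge4$, for all $s>s_c$ if $d=3$, and for $s\ge s_c+\frac1{12}$ in the physical case $d=2$. Their global theorem requires smallness only in the critical norm, even for $d=2$. One may therefore ask whether well-posedness holds for all $s>s_c$ in that case too.

We show that it does not. Uniqueness itself fails, even among strong limits of smooth solutions. The closest result known to us concerns another quasilinear dispersive equation, the skew mean curvature flow. For that flow a threshold strictly above scaling is found in \cite{SM}, also by using a rough background as a wave guide.

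\subsection{The equations}
The fluid occupies $\Omega(t)=\{(x,y)\in\xR^2\times\xR: y<\eta(t,x)\}$ and gravity is normalized to $1$. Let $\phi$ be the velocity potential, $\psi$ its trace on the surface, and $G(\eta)\psi=(\partial_y\phi-\nabla\eta\cdot\nabla_x\phi)|_{y=\eta}$. The pair $U=(\eta,\psi)$ solves the Zakharov/Craig--Sulem system
\begin{equation}\label{ww}
\partial_tU=\cF(U):=\big(G(\eta)\psi,\ -\eta+Q(\eta,\psi)\big),\qquad Q=\tfrac12B^2-\tfrac12|V|^2-BV\cdot\nabla\eta .
\end{equation}
Here the traces of the velocity and the Taylor coefficient are
\begin{equation}\label{BV}
B=\frac{G(\eta)\psi+\nabla\eta\cdot\nabla\psi}{1+|\nabla\eta|^2},\qquad V=\nabla\psi-B\nabla\eta,\qquad a=1+\partial_tB+V\cdot\nabla B .
\end{equation}
The energy is $\mathcal E(U)=\mez\int\psi G(\eta)\psi+\eta^2\,dx$.

\subsection{Main result}
\begin{nota}
As in \cite{Ng}, $Z^s=H^{s+\mez}\times H^{s+\mez}\times H^s\times H^s$. Norms and limits of $U$ in $Z^s$ are those of $(\eta,\psi,V,B)$. A smooth solution is one with values in $H^\infty$.
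\end{nota}

We use the following part of \cite{IPT}, namely the global existence theorem together with its uniform energy bounds. It is stated for the good unknown $\psi^\sharp=\psi-T_B\eta$, where $T_B$ is a paraproduct.

\begin{theo}[\cite{IPT}]\label{ipt}
Let $k\ge3$. If smooth data $(\eta,\psi^\sharp)(0)$ are small enough in $\dot B^2_{2,1}\times\dot B^{5/2}_{2,1}$, the solution of \eqref{ww} is global and smooth, it stays small in that space, and
$$\sup_t\|(\eta,\psi^\sharp)(t)\|_{\dot H^k\times\dot H^{k+1/2}}\le C_k\|(\eta,\psi^\sharp)(0)\|_{H^k\times H^{k+1/2}}.$$
\end{theo}

By Bony's decomposition, $\nabla\psi^\sharp=V+T_{\nabla\eta}B+R(B,\nabla\eta)-T_{\nabla B}\eta$. Hence for $s>\frac32$ the $Z^s$ topology controls $(\eta,\psi^\sharp)$ in $H^{s+\mez}\times H^{s+1}$, and Theorem \ref{ipt} applies to smooth data that are small in $Z^s$. Our result is the following.

\begin{theo}\label{main}
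There exists $\sigma>0$ with the following property. For $\frac32<s\le\frac32+\sigma$ and every $\varepsilon>0$, system \eqref{ww} has two solutions $U,\widetilde U\in C^0([0,\mez],Z^s)$, of norm at most $\varepsilon$, such that
\begin{enumerate}
\item $U(0)=\widetilde U(0)$, but $U$ and $\widetilde U$ coincide on no interval $[0,T]$ with $T>0$;
\item each of them is the limit in $C^0([0,\mez],Z^s)$ of a sequence of smooth solutions;
\item both are of class $C^2$ in $(t,x)$ and satisfy $a\ge\mez$.
\end{enumerate}
\end{theo}

\begin{rema}
In particular the solution map, defined on smooth data, has no continuous extension to a neighborhood of $0$ in $Z^s$, even as a map into distributions. So the threshold for small data well-posedness lies in $(\frac32,\frac32+\frac1{12}]$. We do not determine it: our $\sigma$ is small and we have not optimized it.
\end{rema}

\subsection{On the proof of the main result}
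There are three steps.
\begin{enumerate}
\item \emph{Trapping.} A wave packet of frequency $1$ and width $\mu^{-1}$ disperses in a time $\mu^{-2}$. Its envelope obeys a hyperbolic cubic Schr\"odinger equation \cite{Za,To}. Long waves of frequency about $\mu$ add a potential to this equation through their Stokes drift, an effect that goes back to \cite{LHP}. We show that a prescribed potential of order one can be maintained during $T$ dispersion times by long waves whose critical norm is only about $(\mu T)^{1/2}$. We call these waves the guide.
\item \emph{Amplification.} A trapped packet of small norm $\delta$ feels its nonlinearity after $\delta^{-2}$ dispersion times. We choose the potential so that the packet has exactly one unstable direction. After rescaling to frequency $\lambda$, we obtain a solution that is small in a subcritical norm and multiplies one perturbation by an arbitrary power of $\lambda$.
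\item \emph{Transmission.} We place such amplifiers far apart, with frequencies $\lambda_n\to\infty$. They interact through the tail of the Dirichlet--Neumann operator. The output of amplifier $n+1$ is the input of amplifier $n$. In the limit, a difference between two solutions comes from infinite frequency.
\end{enumerate}

Rough wave guides were used by Smith--Tataru \cite{ST} to disprove Strichartz estimates, and concentrated modes by Burq--G\'erard--Tzvetkov \cite{BGT} to produce instability. Non-uniqueness is derived from an instability in \cite{Vi,ABC}, and from a cascade starting at infinite frequency in \cite{CP}. Distant pieces are glued in \cite{BL}. The fact that the far field of a wave is governed by $\int\eta^2$ underlies Longuet-Higgins' theory of microseisms \cite{LH}.

\section{A review of the Dirichlet--Neumann operator and of the linearized system}

Write $|f|_W=\|\hat f\|_{L^1}$. We use the classical identities (see \cite{La,ABZ})
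\begin{equation}\label{shape}
d_\eta G(\eta)\psi\cdot\dot\eta=-G(\eta)(B\dot\eta)-\cn(V\dot\eta),\qquad G(\eta)B=-\cn V .
\end{equation}

\begin{lemm}\label{symb}
Let $\Theta=\mathrm{id}+d$, $J=\det\nabla\Theta$, $h=\eta\circ\Theta$ and $\widetilde Gf=J\,\big(G(\eta)(f\circ\Theta^{-1})\big)\circ\Theta$. If $|\nabla(d,h)|_W$ is small, then $\widetilde G=|D|+\sum_{n\ge1}\widetilde G_n$, where $\widetilde G_n$ is $n$-linear in $(d,h)$ with symbol bounded by
$$C^n|\xi|^{1/2}|\xi'|^{1/2}|\zeta_1|\cdots|\zeta_n| .$$
Here $\xi',\xi$ are the input and output frequencies and the $\zeta_j$ are those of $(d,h)$. The symbol of $\widetilde G_1$ is a trilinear form in $(\xi,|\xi|)$, $(\xi',|\xi'|)$, $(\zeta_1,|\zeta_1|)$, divided by $|\xi|+|\xi'|+|\zeta_1|$.
\end{lemm}
\begin{proof}
Pull back the Dirichlet form by $(x,y)\mapsto(x,y)+e^{y|D|}(d,h)$. It becomes $\int(I+\mathcal M)\nabla\phi\cdot\nabla\phi'$, where $\mathcal M$ is a power series in $\nabla_{x,y}e^{y|D|}(d,h)$. Let $\mathbb P$ be the orthogonal projection on gradients of functions vanishing at $y=0$. Then $\nabla\phi=\sum_k(-\mathbb P\mathcal M)^k\nabla e^{y|D|}f$, and one may take $\phi'=e^{y|D|}f'$. At each horizontal frequency $\mathbb P$ is a contraction of $L^2_y$. Moreover $e^{y|\zeta|}\le1$ and $\|\nabla e^{ix\cdot\xi+y|\xi|}\|_{L^2_y}=|\xi|^{1/2}$. This gives the bound. Integrating the first order term in $y$ gives the last assertion.
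\end{proof}

All surfaces below have $|\nabla\eta|_W$ small. By Lemma \ref{symb} with $d=0$, the maps $\cF$, $V$, $B$ and their differentials satisfy tame estimates in Sobolev spaces, with a finite loss of derivatives and constants polynomial in the norms of $U$.

\begin{lemm}\label{far}
Let $\eta,\eta'$ be smooth, with $W^{1,\infty}$ norms at most $1$.

$(i)$ There is an absolute $c>0$ such that, for $|x-x'|\ge10$, the kernel of $G(\eta)$ is
$$-\frac{h(x)h(x')}{2\pi|x-x'|^3}\big(1+O(|x-x'|^{-c})\big),\qquad h=1-G(\eta)\eta .$$

$(ii)$ Let $R\ge1$, $|\chi|\le1$ and $|\nabla\chi|\le1/R$. If $\eta=\eta'$ within distance $R$ of the support of $\chi$, then $\|\chi G(\eta)-G(\eta')\chi\|_{L^2\to L^2}\le C/R$.
\end{lemm}
\begin{proof}
$(i)$ Put $R=|x-x'|$. The Green function of $\Omega$ lies between those of $\{y<-1\}$ and $\{y<1\}$. At the points of depth $R^{1/2}$ below $x$ and $x'$, it is therefore $\frac{yy'}{2\pi R^3}(1+O(R^{-1/2}))$. Let $\mathfrak h$ be the bounded harmonic extension of $\eta$, minus $y$. This function is positive, vanishes on $\partial\Omega$, equals $|y|+O(1)$, and has inner conormal derivative $h$. By the boundary Harnack principle \cite{JK}, the quotient of the Green function by $\mathfrak h\otimes\mathfrak h$ is H\"older continuous at scale $R$ in each variable. It remains to take both conormal derivatives.

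$(ii)$ The commutator estimate $\|[G(\eta),\chi]\|_{L^2\to L^2}\le C\|\nabla\chi\|_{L^\infty}$ holds on Lipschitz graph domains \cite{HZ}. So it suffices to bound $\langle(G(\eta)-G(\eta'))f,g\rangle$ for $f,g$ supported at distance at least $R/2$ from the support of $\eta-\eta'$. By \eqref{shape} this is at most the supremum, over $\eta''$ between $\eta$ and $\eta'$, of $\int|\eta-\eta'|\,|G(\eta'')f|\,|G(\eta'')g|$. The commutator estimate bounds the latter by $CR^{-2}\|f\|_{L^2}\|g\|_{L^2}$.
\end{proof}

For coefficients $\fc=(\eta,V,a-1)$ and $z=(z^\eta,z^\psi)$, set
$$\cL_\fc z=\big(G(\eta)z^\psi-\cn(Vz^\eta),\ -V\cdot\nabla z^\psi-az^\eta\big).$$
Any smooth curve $U(t)$, solution or not, defines coefficients $\fc(U)$ by \eqref{BV}, and we write $\cL_U=\cL_{\fc(U)}$. With $\cT_U(\dot\eta,\dot\psi)=(\dot\eta,\dot\psi-B\dot\eta)$, formula \eqref{shape} gives Lannes' identity
$$\cT_U\big(\partial_t-D\cF(U)\big)=(\partial_t-\cL_U)\cT_U .$$
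Both $\cT_U$ and the flow of $\cL_\fc$ preserve the form $\{z,v\}=\int z^\eta v^\psi-z^\psi v^\eta\,dx$. From now on $\|z\|$ denotes the norm in $H^{-1/4}\times H^{1/4}$. This space is its own dual under $\{\cdot,\cdot\}$. The next lemma says that the wave action of high frequencies is conserved.

\begin{lemm}\label{HF}
For every $S\ge1$ there is $k$ such that the following holds. Suppose that $a\ge\mez$ and that the derivatives of $\fc$ in $(t,x)$ of order at most $k$ are bounded by $1$. If $(\partial_t-\cL_\fc)z=f$ on $[t_0,t_1]$, then
$$\sup\|z\|\le C_S\Big(\|z(t_0)\|+\int\|f\|\,dt+(1+t_1-t_0)\sup\|z\|_{H^{-S}}\Big).$$
\end{lemm}
\begin{proof}
We use the decoupling procedure of \cite{Ta}. Modulo smoothing operators, $G(\eta)$ is an elliptic pseudodifferential operator of order one. After conjugation by $\mathrm{diag}(\langle D\rangle^{-1/4},\langle D\rangle^{1/4})$ we have $\cL_\fc=-V\cdot\nabla+\mathcal A$. The operator $\mathcal A$ has order $\mez$, and its principal symbol has two opposite imaginary eigenvalues of modulus comparable to $|\xi|^{1/2}$.

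Let $\Pi$ be a projection modulo smoothing operators whose principal symbol is one of the two spectral projections. Commutation with $\partial_t+V\cdot\nabla$ preserves the order, so $E=[\partial_t-\cL_\fc,\Pi]$ has order $0$. Suppose $E$ has order $-j/2$. Since $E=\Pi E+E\Pi$ modulo smoothing operators, its principal symbol is off-diagonal. It is thus the commutator of the principal symbol of $\mathcal A$ with an off-diagonal symbol of order $-(j+1)/2$. Add this symbol to $\Pi$ and restore the projection property by lower order terms. The order of $E$ drops by $\mez$.

After finitely many steps, $\|(\partial_t-\cL_\fc)\Pi z\|\lesssim\|f\|+\|z\|_{H^{-S}}$. So the derivative of $\{\Pi z,\overline{\Pi z}\}$ is $O\big(\|z\|(\|f\|+\|z\|_{H^{-S}})\big)$. For real $z$, G\aa rding's inequality gives $\|z\|^2\lesssim|\{\Pi z,\overline{\Pi z}\}|+\|z\|_{H^{-S}}^2$. The lemma follows.
\end{proof}

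\section{Proof of Theorem \ref{main}}

The building block is the following approximate solution, which we call an amplifier.

\begin{prop}\label{amp}
There exist $\sigma>0$ and $C_0$ with the following property. Let $K\ge C_0$, $r\ge2K$, $t_*\in[\frac14,\mez]$, and let $\lambda$ be large in terms of $K$ and $r$. There are smooth $\bar U,v^+,v^-$ on $[0,1]$ and a continuous nondecreasing function $w$, equal to $1$ on $[0,\frac18]$ and to $\lambda^K$ on $[t_*,1]$, such that:

$(i)$ $\|\bar U\|_{Z^{3/2+\sigma}}+\|\bar a-1\|_{L^\infty}\le\lambda^{-\sigma}$. For $|\alpha|\le r$, the $L^2$ norms of $\partial_{t,x}^\alpha\bar U$ and $w^{\mp1}\partial_{t,x}^\alpha v^\pm$ are at most $\lambda^{|\alpha|+C_0}$. The $H^r$ norms of $\partial_t\bar U-\cF(\bar U)$ and $(\partial_t-\cL_{\bar U})v^\pm$ are at most $\lambda^{-r}$. The functions $\bar U(0)$, $v^+(0)$, $v^-(t_*)$ are supported in the unit disc, and $\{v^+,v^-\}(0)=1$.

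$(ii)$ Suppose $\|\partial_{t,x}^\alpha(\fc-\fc(\bar U))\|_{L^\infty L^2}\le\lambda^{-C_0}$ for $|\alpha|\le C_0$. If $(\partial_t-\cL_\fc)z=f$ on $[t',t'']$, then
$$\sup\|z\|\le\lambda^{C_0}\Big(\|z(t')\|+\int\|f\|\,dt+\sup w\,|\{z,v^-\}|\Big).$$

$(iii)$ Let $F^-=\int\bar\eta\,(v^-)^\eta dx$ and $F^+=\lambda^{-K}\int\bar\eta\,(v^+)^\eta dx$. There are numbers $J^\pm$ with $|J^\pm|\ge\lambda^{-C_0}$ such that, for all $\varphi\in C_0^2((0,1))$,
$$\int\varphi F^\pm dt=J^\pm\big(\varphi(t_*)+O(\lambda^{-\sigma}\|\varphi\|_{C^2})\big).$$
\end{prop}

We prove it in \S\S\ref{s:env}--\ref{s:amp}. There we work at frequency one, and at the end we apply a time translation and the scaling $(\eta,\psi)\mapsto(\lambda^{-1}\eta,\lambda^{-3/2}\psi)(\lambda^{1/2}t,\lambda x)$.

\begin{nota}
Fix a small absolute constant $\epsilon>0$. Define $\mu,\delta,\sigma$ and the slow variables by
$$\delta=\mu^\epsilon,\qquad\lambda^{1/2}=\mu^{-2}\delta^{-3},\qquad\sigma=\epsilon/10,\qquad\tau=\mu^2t,\qquad X=\mu(x-\tfrac t2e_1).$$
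Time runs over an interval $I=[t_-,t_+]$ of length $\lambda^{1/2}$, placed so that $t_*$ corresponds to the value $\tau=\tau_1$ defined in \eqref{tau1}.

We write $f\lap g$, or $f=O_*(g)$, if $|f|\le C'\delta^{-C}g$ with $C$ absolute. The constant $C'$ may depend on all parameters except $\mu$. We take $\epsilon$ so small that $\delta^{-C}\le\mu^{-1/1000}$ for the finitely many $C$ that occur. The integer $M$ below is large in terms of $K,r,\epsilon$. An error is \emph{negligible} if it is $O(\mu^N)$ in $H^N$, with $N\to\infty$ as $M\to\infty$. Finally $o(1)$ refers to $\mu\to0$.
\end{nota}

\subsection{An unstable solution of the envelope equation}\label{s:env}
Let $L=\frac18\partial_1^2-\frac14\partial_2^2$, acting in $X$. Its symbol is the quadratic part of $|\xi|^{1/2}$ at $e_1$.

For $1<\ell\le2$, the P\"oschl--Teller operator $-\partial^2-\ell(\ell+1)\operatorname{sech}^2$ has exactly two eigenvalues, $-\ell^2$ and $-(\ell-1)^2$. The eigenfunctions are $\operatorname{sech}^\ell$ and $\sinh\operatorname{sech}^\ell$. Rescaling the cases $\ell=2$ and $\ell=\frac32$ and adding constants, we get operators
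$$h_1=-\tfrac18\partial_1^2+V_1(X_1),\qquad h_2=-\tfrac14\partial_2^2+V_2(X_2),$$
both with eigenvalues $0$ and $1$. Differentiating the eigenvalues in $\ell$ shows that the expectation of $V_j$ in the second state exceeds that in the first by $2\ell(\ell+1)/(4\ell^2-1)$. This is $\frac45$ for $j=1$ and $\frac{15}{16}$ for $j=2$.

Put $H_0=h_2-h_1=L+V_2-V_1$. Its pure point subspace $E$ is spanned by the four normalized products $e_{jk}$ of eigenfunctions, and $H_0e_{jk}=(k-j)e_{jk}$. The functions $q_0=(e_{00}+e_{11})/\sqrt2$ and $q_1=(e_{00}-e_{11})/\sqrt2$ lie in its kernel, and
\begin{equation}\label{nondeg}
\langle Lq_0,q_1\rangle=-\langle(V_2-V_1)q_0,q_1\rangle=\tfrac12\big(\tfrac{15}{16}-\tfrac45\big)\ne0 .
\end{equation}
With $\rho=q_1/q_0$ we have $H_0(q_1^2/q_0)=q_0\big(\frac14(\partial_1\rho)^2-\mez(\partial_2\rho)^2\big)$. This does not vanish identically, as one sees on the axis $X_2=0$. So there is a real $f_0\in C_0^\infty(\{q_0\neq0\})$ such that $Y=-H_0f_0/q_0$ satisfies $\int Yq_1^2=-\beta<0$. We fix $f_0$ small and set
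$$q=q_0+\delta^2f_0,\qquad W_\delta=V_2-V_1-\delta^2H_0f_0/q-\delta^2q^2 .$$
Then $(L+W_\delta+\delta^2q^2)q=0$.

Let $\mathcal A$ be the real-linear operator $b\mapsto-i\big(Yb+q_0^2(b+\bar b)\big)$, compressed to $E$ and averaged along the $2\pi$-periodic flow of $H_0$. It has two blocks.
\begin{itemize}
\item On the span of $e_{10},e_{01}$, its Hamiltonian is the average of $\int Y|b|^2+2q_0^2(\RE b)^2$. This is positive definite for small $f_0$, so the flow is bounded.
\item On the span of $q_0,q_1$, write $b=\sum(x_j+iy_j)q_j$ and $Q_{jk}=2\int q_0^2q_jq_k$. Since $Yq_0\perp\ker H_0$, the flow is
$$\dot x_0=0,\qquad\dot x_1=-\beta y_1,\qquad\dot y_1=-(Q_{11}-\beta)x_1-Q_{01}x_0,\qquad\dot y_0=-Q_{00}x_0-Q_{01}x_1 .$$
\end{itemize}
Thus $\mathcal A$ has two simple eigenvalues $\pm\mathfrak g$, with $\mathfrak g=\sqrt{\beta(Q_{11}-\beta)}>0$. The real parts of the corresponding eigenvectors $b_0^\pm$ are nonzero multiples of $q_1$. The other eigenvalues are imaginary. Define $\tau_1$ and $w$ by
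\begin{equation}\label{tau1}
e^{\mathfrak g\delta^2\tau_1}=\lambda^K,\qquad w=\exp\big(\mathfrak g\delta^2\min(\max(\tau,0),\tau_1)\big).
\end{equation}
Then $\tau_1=O(\delta^{-2}|\log\delta|)$, while $\tau$ runs over an interval of length $\delta^{-3}$. Let $\one$ be the indicator function of $[0,\tau_1]$.

Let $A$ be the solution of
\begin{equation}\label{nls}
i\partial_\tau A=(L+\one W_\delta+|A|^2)A
\end{equation}
that equals $\delta q$ on $[0,\tau_1]$. Outside this interval, the standard small data theory in weighted spaces applies. It gives $\|A\|_{L^\infty}\lesssim\delta\langle\dist(\tau,[0,\tau_1])\rangle^{-1}$, and the profile of $A$ under the free flow is $O(\delta)$ in the Schwartz class. Likewise, linearized solutions with Schwartz data have bounded profiles there.

We will only be able to produce a potential $W(X)$ with the following properties:
\begin{equation}\label{W}
\begin{gathered}
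W\text{ is real},\qquad\|W\|_{L^\infty}\le C,\qquad\operatorname{supp}\widehat W\subset\{|\Xi|\le\delta^{-10}\},\\
W=W_\delta+O_*(\mu^{1/10})\quad\text{for }|X|\le1/(4\delta).
\end{gathered}
\end{equation}
Let $P$ be the projection on frequencies $|\Xi|\le\mu^{-3/10}$, and consider
\begin{equation}\label{lin}
\partial_\tau b=-i(L+\one W)b-iP\big(2|A|^2Pb+A^2\overline{Pb}\big)+f .
\end{equation}
Its propagator $\cS(\tau,\tau')$ preserves $\{b,b'\}=2\IM\int\bar bb'$.

\begin{lemm}\label{env}
There are solutions $b^\pm$ of \eqref{lin} with $f=0$ such that $b^+(0)=b_0^+$, $b^-(\tau_1)\in\xR b_0^-$ and $\{b^+,b^-\}=1$. They have the following properties, where the norm in $(i)$ and $(ii)$ is either $\|b\|_{L^2}$ or $\|(1+\delta^{200}|D|^2)b\|_{L^2}$.

$(i)$ $\|b^\pm\|\lap w^{\pm1}$, and $\|\cS(\tau,\tau')\|+\|\cS(\tau',\tau)\|\lap w(\tau)/w(\tau')$ for $\tau\ge\tau'$.

$(ii)$ Given $f$, $g$ and $\tau'$, let $p=-\{g,b^-(\tau')\}-\int_{\tau\ge\tau'}\{f,b^-\}d\tau$. The solution with $b(\tau')=g+pb^+(\tau')$ is $O_*(\|g\|+\int\|f\|)$ for $\tau\ge\tau'$. The symmetric statement holds backwards in time, with $b^+$ and $b^-$ exchanged.

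$(iii)$ Let $\nu^-=\RE\langle(\one W_\delta+|A|^2)A,b^-\rangle$, and define $\nu^+$ in the same way from $\lambda^{-K}b^+$. Then $j^\pm=\int\nu^\pm d\tau$ satisfies $|j^\pm|\ge1$, $\int|\nu^\pm|\lesssim|j^\pm|$ and $\int(1-\one)|\nu^\pm|\lesssim\delta|j^\pm|$.
\end{lemm}
\begin{proof}
Outside $[0,\tau_1]$ the propagator is uniformly bounded in $L^2$. On $[0,\tau_1]$ the equation is autonomous, of the form $\partial_\tau b=-iHb+\delta^2\mathcal Kb$ with $H=H_0+W-W_\delta$. The operator $\mathcal K$ is a sum of two bounded operators, one multiplied on both sides by $\langle X\rangle^{-1}$ and the other by $\langle X\rangle^{-1}P$ and its adjoint. Also $(H-H_0)e_{jk}=o(\delta^2)$.

\emph{Step 1.} We claim that, for $P'=1$ or $P'=P$,
\begin{equation}\label{rage}
\lim_{T\to\infty}\ \limsup_{\mu\to0}\ \sup_{b\perp E,\ \|b\|_{L^2}=1}\ \frac1T\int_0^T\|\langle X\rangle^{-1}P'e^{-i\tau H}b\|_{L^2}^2\,d\tau=0 .
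\end{equation}
The potential $H-L$ is uniformly bounded. By the local smoothing estimate for $L$ \cite{KPV} and Duhamel's formula on unit intervals, the frequencies $|\Xi|>N$ of $e^{-i\tau H}b$ contribute $O(1/N)$. The operator $\langle X\rangle^{-1}1_{|D|\le N}$ is compact, and $e^{i\tau H}\to e^{i\tau H_0}$ strongly. So for the remaining frequencies we may replace $H$ by $H_0$. The RAGE theorem, in its uniform form \cite[Theorem XI.115]{RS}, then gives \eqref{rage}.

\emph{Step 2.} Given $\varepsilon>0$, take $T\in2\pi\mathbf N$ large and then $\mu$ small. By \eqref{rage} and Duhamel's formula to first order, the time $T$ map is
$$\mathcal U\oplus e^{\delta^2T\mathcal A}+O(\varepsilon\delta^2T)\quad\text{on }E^\perp\oplus E,$$
with $\mathcal U$ unitary. The eigenvalues $e^{\pm\mathfrak g\delta^2T}$ are at distance $\gtrsim\delta^2T$ from the rest of the unperturbed spectrum, so they persist. Since $\varepsilon$ is arbitrary, the autonomous equation has solutions
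$$b_*^\pm=e^{\pm(\mathfrak g+o(1))\delta^2\tau}(b_0^\pm+o(1)).$$
On their symplectic orthogonal, its flow is $O(e^{\varepsilon'\delta^2|\tau|})$ for each fixed $\varepsilon'>0$ and small $\mu$. To see this, use a norm in which the remaining block of $\mathcal A$ has growth rate below $\varepsilon'/2$. As $\delta^2\tau_1=O(|\log\mu|)$, this bound is $\mu^{-o(1)}$.

\emph{Step 3.} Define $b^\pm$ by their data. Then $b^+$ is a multiple of $b_*^+$ up to $O(\mu^{-o(1)})$, and $b^-$ is a multiple of $b_*^-$ up to $O(\mu^{-o(1)}\lambda^{-K})$. Both factors have modulus $\mu^{o(1)}$. Hence $(i)$ holds in $L^2$ with constant $\mu^{-o(1)}$, and
\begin{equation}\label{rank}
\|\cS(\tau,\tau')g-\{g,b^-(\tau')\}b^+(\tau)\|_{L^2}\le\mu^{-o(1)}\|g\|_{L^2}\qquad(\tau\ge\tau').
\end{equation}
Duhamel's formula gives $(ii)$ in $L^2$.

Commuting \eqref{lin} with $\mathfrak m=1+\delta^{200}|D|^2$ produces a source $O(\delta^{50}\|\mathfrak mb\|_{L^2})$, which is absorbed over a time $\delta^{-3}$. This gives $(i)$ in the second norm. By \eqref{rank}, any solution is bounded by $\mu^{-o(1)}$ times the sum of its data, its source and $\sup w|\{b,b^-\}|$. We apply this to $\mathfrak mb$ and use $\{\mathfrak mb,b^-\}=\{b,\mathfrak mb^-\}$ to get $(ii)$ in the second norm.

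Finally, on $[0,\tau_1]$ we have $(W_\delta+|A|^2)A=-\delta Lq$. By \eqref{nondeg}, $\nu^-=\delta c_\mu e^{-(\mathfrak g+o(1))\delta^2\tau}+O(\lambda^{1-K})$ there, with $|c_\mu|=\mu^{o(1)}$. The integral of $|\nu^-|$ outside $[0,\tau_1]$ is $O(\delta^3|c_\mu|)$. The same argument applies to $\nu^+$, and $(iii)$ follows.
\end{proof}

\subsection{The guide}
To avoid homogeneous norms, we set
$$\omega(\xi)=(|\xi|+\mu^{10})^{1/2},\qquad u=\tfrac1{\sqrt2}\big(\omega(D)^{-1/2}\eta+i\omega(D)^{1/2}\psi\big).$$
The two forms $\{\cdot,\cdot\}$ agree under this identification. System \eqref{ww} reads $i\partial_tu=\omega u+\sum_{n\ge1}\cN_n(u)$, where $\cN_n$ is $n$-linear in $(u,\bar u)$ and $\cN_1=O(\mu^5)$. Let $\omega_{\min}$ and $\omega_{\max}$ be the extreme values of $\omega$ over the input and output frequencies. The symbols satisfy
\begin{equation}\label{Nn}
|\cN_2|\lesssim\omega_{\min}^{3/2}\omega_{\max}^2,\qquad|\cN_n|\le C^n\omega_{\min}^{1/2}\omega_{\max}^{(5n-4)/2}\quad(n\ge2).
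\end{equation}
The second bound follows from Lemma \ref{symb}. For the first, the cubic part of the energy is $\mez\int\eta\,(|\nabla\psi|^2-(|D|\psi)^2)$, and $0\le|\xi||\xi'|+\xi\cdot\xi'\le2\min(|\xi+\xi'|^2,|\xi||\xi'|)$.

For a multilinear term with output frequency $\xi=\sum\pm\xi_j$, where minus signs correspond to conjugated factors, the \emph{phase} is $\Phi=\omega(\xi)-\sum\pm\omega(\xi_j)$. To \emph{remove} the term means to substitute $u+\cB$ for $u$, where $\cB$ has the same symbol divided by $-\Phi$. For quadratic terms $|\Phi|\ge\omega_{\min}/2$, because $\omega^2$ is subadditive. All multilinear terms are estimated by Young's inequality on the Fourier side, so symbols may be cut off sharply.

The guide $u_g$ is a solution of the system whose nonlinearity is projected on $|\xi|\le\mu\delta^{-11}$. We measure it in $\cF L^1$ and in $L^2$, with the weight $1+(\delta^{10}|\xi|/\mu)^M$. Removing $\cN_2$ gives $u_g=\gamma+\cB_2(\gamma,\gamma)$. By \eqref{Nn}, where the $\cF L^1$ norm of $\gamma$ is $O_*(1)$, we have in both norms
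\begin{equation}\label{gam}
\cB_2(\gamma,\gamma)=O_*(\mu^{5/4})\gamma,\qquad i\partial_t\gamma=\omega\gamma+O_*(\mu^3)\gamma ,
\end{equation}
and the same bounds hold for the differentials.

We take $u_g(t_-)=\gamma^0(t_-)$, where $\gamma^0$ is a solution of $i\partial_t\gamma^0=\omega\gamma^0$ such that
\begin{equation}\label{gam0}
\operatorname{supp}\widehat{\gamma^0}\subset\{\mu\le|\xi|\le\mu\delta^{-9}\},\qquad|\gamma^0|_W\lap1,\qquad\|\gamma^0\|_{L^2}\lap\mu^{-9/5}.
\end{equation}
Since $|I|\lap\mu^{-2}$, the solution exists on $I$ and equals $\gamma^0$ up to a relative error $O_*(\mu)$. Thanks to the weight, the projection makes a negligible error.

Let $(\eta_g,\psi_g)$ correspond to $u_g$. A Neumann series gives $f_g$, with spectrum in $|\xi|\le\mu\delta^{-11}$, such that the entire harmonic function $\phi_g=e^{y|D|}f_g$ equals $\psi_g$ on $y=\eta_g$ up to a negligible error. Let $(\eta_1,\psi_1)$ correspond to $\gamma$, and set
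$$d=\nabla\omega^{-2}\eta_1,\qquad\Theta=\mathrm{id}+d,\qquad P_g=\partial_t\phi_g+\tfrac12|\nabla_{x,y}\phi_g|^2+y .$$
In $\cF L^1$ and for $|y|\le1$,
\begin{equation}\label{sizes}
\eta_g,\ d=O_*(\mu^{1/4}),\qquad\nabla_{x,y}\phi_g=O_*(\mu^{3/4}),\qquad\partial_yP_g-1=O_*(\mu^{5/4}),
\end{equation}
and each further derivative in $(x,y)$ gains a factor $O_*(\mu)$. The Stokes drift is
$$S=(\nabla\Theta)^{-1}\big(\nabla_x\phi_g(\Theta,\eta_g\circ\Theta)-\partial_td\big).$$
Since $\partial_td=\nabla\psi_1+O_*(\mu^3)$, we have $S=S_2+O_*(\mu^3)$ with
\begin{equation}\label{S2}
S_2=(d\cdot\nabla+\eta_1|D|)\nabla\psi_1+\nabla f_2=O_*(\mu^2).
\end{equation}
The index $2$ denotes the part quadratic in $\gamma$. Let $\bar S(\gamma)$ be the part of $S_2$ in which the two frequencies satisfy $|\pm\omega(\zeta_1)\pm\omega(\zeta_2)|\le\mu^{5/8}$.

\begin{lemm}\label{guide}
There are $\gamma^0$ satisfying \eqref{gam0} and $W$ satisfying \eqref{W} such that
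$$\int_I\|e_1\cdot\bar S(\gamma)-\mu^2\one(\tau)W(X)\|_{L^\infty}\,dt\lap\mu^{1/10}.$$
Moreover the data of the guide at time $t_-$ are negligible for $|x|\ge\mu^{-3}$.
\end{lemm}
\begin{proof}
We may replace $\gamma$ by $\gamma^0$.

\emph{Step 1.} Consider plane waves $\gamma_k$ with frequencies $\zeta_k$ in the range \eqref{gam0} and $|\zeta_k|=\rho+O_*(\mu^{3/2})$. Only the products $\gamma_k\bar\gamma_l$ contribute to $\bar S$. The kinematic condition gives $|D|f_2=\partial_t\eta_2+\cn(\eta_1\nabla\psi_1)+O(\mu^5)$. For these products both terms have symbols $O_*(\mu^{5/2})$, because they vanish when $|\zeta_k|=|\zeta_l|$. Computing the remaining part of \eqref{S2}, we find, up to symbols $O_*(\mu^{5/2})$,
\begin{equation}\label{drift}
\bar S=\sum_{k,l}\frac{\rho^2+\zeta_k\cdot\zeta_l}{2\rho}\,(\zeta_k+\zeta_l)\,\gamma_k\bar\gamma_l .
\end{equation}

\emph{Step 2.} Cut $W_\delta$ off smoothly between $|X|=1/(4\delta)$ and $|X|=1/(2\delta)$. Extend the result with period $1/\delta$ in $X_1$ and antiperiod $1/\delta$ in $X_2$. Since $\widehat{W_\delta}$ is a measure with uniformly bounded moments, we obtain for $|X|\le1/(4\delta)$
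$$W_\delta=\sum_{1\le j\le\delta^{-4}}\RE(c_je^{ik_j\cdot X})+O(\delta^\infty),\qquad\sum|c_j|\le C,\quad|k_j|\le1/\delta,\quad|k_j\cdot e_2|\ge\delta .$$
Put $\Xi_j^\pm=j\delta^{-4}k_j^\perp/|k_j|\pm k_j/2$. These two vectors have equal length and positive scalar product, and $|e_1\cdot\Xi_j^\pm|\le|e_1\cdot(\Xi_j^++\Xi_j^-)|$.

By \eqref{drift}, we can choose amplitudes $\alpha_j^\pm=O_*(1)$ of equal modulus so that the waves $\alpha_j^\pm e^{i\Xi_j^\pm\cdot X}$ contribute $\RE(c_je^{ik_j\cdot X})$, plus two constants $O(|c_j|)$, to $\mu^{-2}e_1\cdot\bar S$. We cancel the sum of all these constants with a single additional wave, of frequency $\pm j\delta^{-4}e_1$ for the next value of $j$.

\emph{Step 3.} We replace each plane wave by a beam. Let $h=\mu^{1/10}$. Let $\chi$ be a real mollification of $\one$ at scale $h$ with $\operatorname{supp}\hat\chi\subset[-1/h,1/h]$. For a wave $\alpha e^{i\Xi_0\cdot X}$, let $g_h(\theta)\ge0$ be a smooth bump of width $h$ and integral $1$, centered at the polar angle of $\Xi_0$. Let $\xi=\mu\,\Xi(\theta,\varsigma)$ be the vector of polar angle $\theta$ and length close to $\mu|\Xi_0|$ such that
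$$\omega(\xi)-\tfrac12\xi\cdot e_1=\omega(\mu\Xi_0)-\mu^2\varsigma .$$
Then $|\xi|=\mu|\Xi_0|+O_*(\mu^{3/2})$. We define $\gamma^0$ as the sum of the free waves
$$\frac\alpha{2\pi}e^{-it\omega(\mu\Xi_0)}\int\hat\chi(\varsigma)e^{i\varsigma\tau}f(X,\varsigma)\,d\varsigma,\qquad f(X,\varsigma)=\int g_h(\theta)e^{i\Xi(\theta,\varsigma)\cdot X}d\theta .$$
The Jacobian of $(\theta,\varsigma)\mapsto\xi$ is $\mu^{7/2}$ up to powers of $\delta$. So $\|\gamma^0\|_{L^2}^2\lap\mu^{-7/2}h^{-1}$, and \eqref{gam0} holds. For $t\in I$, the function $\widehat{\gamma^0}$ is smooth at the scale $\mu^{5/2}\delta^C$, which gives the localization.

We have $|f|\le1$, and $|f|\lesssim h^{-1}|X|^{-1/2}$ by van der Corput's lemma. Also $|f(X,\varsigma)-f(X,0)|\lap\mu^{3/2}h^{-1}|X|$. Therefore $f(X,\varsigma)=f(X,0)+O_*(\mu^{2/5})$ uniformly in $X$. For $|X|\le1/\delta$ we have $f(X,0)=e^{i\Xi_0\cdot X}+O_*(h)$.

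Beams with different indices $j$ have time frequencies at distance at least $\mu^{1/2}\delta^C$, so their products do not enter $\bar S$. For two beams with the same index, the symbol in \eqref{drift} is constant up to $O_*(\mu^2h)$. Hence
$$\mu^{-2}e_1\cdot\bar S=\chi(\tau)^2W(X)+O_*(h),$$
where $W$ is the sum of Step 2 with each $e^{i\Xi_0\cdot X}$ replaced by $f(X,0)$. This $W$ satisfies \eqref{W}, and $\|\chi^2-\one\|_{L^1}\lesssim h$.
\end{proof}

\subsection{Reduction of the system}
We look for $U$ in the form
\begin{equation}\label{ansatz}
\eta=\eta_g+(\tilde\eta/J)\circ\Theta^{-1},\qquad\psi=\phi_g(x,\eta)+\tilde\psi\circ\Theta^{-1},\qquad J=\det\nabla\Theta .
\end{equation}
Subtract $\phi_g$ from the potential in the kinematic and Bernoulli conditions, and change variables by $\Theta$. Up to the negligible residual of the guide, \eqref{ww} becomes
\begin{equation}\label{tilde}
\begin{aligned}
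\partial_t\tilde\eta&=\widetilde G\tilde\psi-\cn\big(\tilde\eta\,(\nabla\Theta)^{-1}(\mathbf v-\partial_td)\big),\\
\partial_t\tilde\psi&=-(\nabla\Theta)^{-1}\big(\nabla_x\phi_g(\Theta,\eta\circ\Theta)-\partial_td\big)\cdot\nabla\tilde\psi-\mathbf a\,\tilde\eta/J+Q(\eta,\tilde\psi\circ\Theta^{-1})\circ\Theta .
\end{aligned}
\end{equation}
Here $\mathbf v$ and $\mathbf a$ are the means of $\nabla_x\phi_g(\Theta,y)$ and $\partial_yP_g(\Theta,y)$ for $y$ between $\eta_g\circ\Theta$ and $\eta\circ\Theta$.

Let $\tilde u$ be the complex variable attached to $(\tilde\eta,\tilde\psi)$. We multiply all terms of its equation other than $\omega\tilde u$ by a smooth frequency cutoff $\Pi$, equal to $1$ for $|\xi|\le1/\delta$ and to $0$ for $|\xi|\ge2/\delta$. We work with functions whose spectrum lies in $|\xi|\le2/\delta$, and use the norm
$$\|u\|_m=\|m(D)u\|_{L^2},\qquad m(\xi)=1+|\xi|^M+\kappa^{-2}\dist(\xi,\xZ e_1)^2,\qquad\kappa=\mu\delta^{-100}.$$
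We also use the norm of $H^{S_0}$, where $S_0\le M/4$ depends only on $\epsilon$ and is fixed in \S\ref{s:amp}. Note that $m(\xi_1+\dots+\xi_n)\le3n^M\max m(\xi_j)$ and, by Cauchy--Schwarz,
\begin{equation}\label{wiener}
|\langle D\rangle^{M/4}u|_W\lap\mu\|u\|_m .
\end{equation}

Consider a multilinear term with $n\ge1$ factors $u$ or $\bar u$ and any number of factors $\gamma$ or $\bar\gamma$. We say that it has \emph{size} $\beta$ if its symbol is $O_*(\beta\mu^{1-n})$. By \eqref{wiener}, for $\|u\|_m\le1$ such a term and its derivatives in $(\gamma,u)$ are $O_*(\beta)$ in $\|\cdot\|_m$, and its differential in $u$ is $O_*(\beta)$ on $H^{S_0}$. Sizes multiply under substitution. All series below converge geometrically, and we use the same word for their sums.

Let $P$ now denote the projection on $|\xi-e_1|\le\mu^{7/10}$. This is the previous $P$ after modulation.

\begin{lemm}\label{nf}
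There is a change of unknown $\tilde u=u+\cB(\gamma,u)$, with $\cB$ of size $\mu^{1/10}$, that turns the truncated system into
\begin{equation}\label{red}
i\partial_tu=\omega u+\Pi(\bar S\cdot Du)+P(|Pu|^2Pu)+\cZ(u)+\mathcal R(\gamma,u).
\end{equation}
The term $\mathcal R$ has size $\mu^{21/10}$. The term $\cZ$ is cubic in $(u,\bar u)$ with symbol $O_*(\omega_{\min}^{1/2})$. It is supported where $|\Phi|\le\mu^{19/10}$ and at least one of the four frequencies lies outside the band of $P$.
\end{lemm}
\begin{proof}
Expand \eqref{tilde} using Lemma \ref{symb} and \eqref{sizes}. Apart from the drift $S$, the guide enters only through coefficients that are $O_*(\mu^{5/4})$. Hence, up to terms of size $\mu^{9/4}$,
$$i\partial_t\tilde u=\omega\tilde u+\Pi\big(\cP(\gamma)\tilde u+S_2\cdot D\tilde u+\cN_2(\tilde u)+\cN_3(\tilde u)\big).$$
The operator $\cP$ is real-linear in $\gamma$ and in $\tilde u$. If $\zeta$ is the frequency of $\gamma$, its symbol satisfies
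$$|p|\lesssim\omega(\xi)^{1/2}\omega(\xi')^{1/2}\omega(\zeta)^{5/2}.$$
By the explicit form of $\widetilde G_1$, when $|\xi|\ge\mu^{1/2}$ a common shift of $\xi,\xi'$ by $O_*(\mu)$ changes $p$ by $O_*(\mu^{1/2}\omega(\zeta)^{5/2})$. We include the smooth factor $\Pi$ in the symbols.

\emph{Step 1.} The part of $\cP$ where $\min(\omega(\xi),\omega(\xi'))\le\mu^{3/2}$ has size $\mu^{9/4}$. We remove the rest by a term $\cB_1(\gamma)u$ of size $\mu^{3/4}$. We remove $\cN_2$ by $\cB_2(u,u)$, of size $\mu$. Up to size $\mu^{9/4}$, the right-hand side is now $\omega u$ plus
\begin{equation}\label{cubic}
\big(S_2\cdot D+\cP\cB_1\big)u+2\cN_2(u,\cB_1u)+\big(\cN_3(u)+2\cN_2(u,\cB_2(u,u))\big).
\end{equation}
The three groups have sizes $\mu^2$, $\mu^{7/4}$ and $\mu^2$.

\emph{Step 2.} In the first group, the region $|\xi|\le\mu^{1/2}$ has size $\mu^{9/4}$. Assume $|\xi|\ge\mu^{1/2}$. Then the antilinear part of $\cB_1$ has size $\mu^{5/4}$ and may be ignored. The antilinear part of $\cP$ gives terms with $|\Phi|\gtrsim\mu^{1/4}$. For the other terms, $\Phi=-\omega_1-\omega_2+O_*(\mu^{3/4})$, where $\omega_j=\pm\omega(\zeta_j)$ are the signed frequencies of the two guide factors.

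We remove the antilinear terms and those with $|\omega_1+\omega_2|>\mu^{5/8}$. What remains of $S_2\cdot D$ is $\bar S\cdot D$. After symmetrization in the two guide factors, what remains of $\cP\cB_1$ has the symbol
$$\frac{p_1p_2}2\Big(\frac1{\omega_1}+\frac1{\omega_2}\Big)+O_*(\mu^{9/4})=O_*(\mu^{3/2}|\omega_1+\omega_2|+\mu^{9/4})=O_*(\mu^{17/8}),$$
where $p_j$ is the value of $p$ at $(\zeta_j,\xi')$.

In the second group, suppose that the output or a factor $u$ has frequency at most $\mu^{1/2}$. Then \eqref{Nn} gains $\mu^{3/8}$, and the size is $\mu^{17/8}$. Otherwise $|\Phi|\gtrsim\mu^{1/4}$, since the guide changes the quadratic phase only by $O_*(\mu^{1/2})$, and we remove the term. The substitutions of this step have size $\mu^{11/8}$, so they create terms of size at most $\mu^3$.

\emph{Step 3.} The third group has symbol $O_*(\omega_{\min}^{1/2})$ and does not involve the guide. If its four frequencies lie in the band of $P$, the factors must be $u,u,\bar u$. The intermediate frequency in $\cN_2(u,\cB_2)$ is then close to $2e_1$ or to $0$, and by \eqref{Nn} the second case contributes $O(\mu^{7/10})$. So the symbol equals, up to $O(\mu^{1/3})$, its value for a monochromatic wave. This value is $1$: Stokes' frequency correction is half the square of the amplitude, and the amplitude is $\sqrt2|u|$.

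If some frequency lies outside the band, we remove the part where $|\Phi|>\mu^{19/10}$. The substitution has size $\mu^{1/10}$ and creates terms of size $\mu^{21/10}$. The remaining part is $\cZ$.
\end{proof}

Choose smooth multipliers with $\chi_1^2+\chi_2^2=1$, where $\chi_1=1$ on the band of $P$ and $\chi_1$ is supported in the band of twice the radius. For an envelope $b$, put
$$\iota b=\chi_1(D)\big(\mu e^{i(x_1-\omega(e_1)t)}b(\tau,X)\big),\qquad u_0=\iota A .$$

\begin{lemm}\label{linred}
Suppose that $\|u-u_0\|_m\lap\mu^{1/10}$ on $I$, and linearize \eqref{red} in $u$ along this curve. Use either $\|\cdot\|_m$ or the $H^{S_0}$ norm.

$(i)$ The propagator satisfies the bounds of Lemma \ref{env} $(i)$. A solution that equals $\iota b^++O_*(\mu^{1/10}w)$ at $t_-$, or $\iota b^-+O_*(\mu^{1/10}/w)$ at $\tau=\tau_1$, does so on all of $I$.

$(ii)$ Let $t'\in I$ and $e=\iota b^+(t')/w(t')+O_*(\mu^{1/10})$. Given $g$ and a source $f$, there is a real $p$, linear in $(f,g)$, such that $p$ and the solution with value $g+pe$ at $t'$ are $O_*(\|g\|+\int\|f\|)$ on $[t',t_+]$. If $g=0$ and $f=\mu^2\iota f_1$, then $p/w(t')$ is the number given by Lemma \ref{env} $(ii)$ for the source $f_1$ cut off by $\chi_1^2$, up to $O_*(\mu^{1/10}\int\|f\|)$. The same holds backwards in time with $e=w\,\iota b^-+O_*(\mu^{1/10})$.
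\end{lemm}
\begin{proof}
We first show that
\begin{equation}\label{schur}
D\cZ(u_0)=O_*(\mu^{21/10}).
\end{equation}
Up to $O(\mu^\infty)$, the two frequencies $\zeta_1,\zeta_2$ of $u_0$ are within $\kappa$ of $e_1$, and $|\hat u_0|\lesssim\mu^{-1}$. The weights at the input frequency $\xi'$ and the output frequency $\xi$ are then comparable. If $\xi$ or $\xi'$ is below $\mu^{1/2}$, the symbol gains $\mu^{1/8}$.

Otherwise suppose that $\xi'$ is outside the band. For fixed $\xi$ and $\zeta_2$, we have $\nabla_{\zeta_1}\Phi=\pm(\nabla\omega(\xi')-\nabla\omega(\zeta_1))$. This vector has length $\gtrsim\mu^{7/10}$ and almost constant direction. So the set of $\zeta_1$ with $|\Phi|\le\mu^{19/10}$ has measure $\lesssim\kappa\mu^{6/5}\lap\mu^2\mu^{1/5}$. If $\xi$ is outside the band, we argue in the same way with $\xi'$ fixed. In both cases one of the two Schur bounds gains $\mu^{1/5}$, which proves \eqref{schur}.

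We now build a parametrix $v=\chi_1v_1+\chi_2v_2$. The envelope of $v_1$ solves \eqref{lin}, and $v_2$ solves $i\partial_tv_2=\omega v_2+\Pi(\bar S\cdot Dv_2)$. The data and the source of $v_j$ are $\chi_jg$ and $\chi_jf$. The flow of the second equation is uniformly bounded. Indeed $\Pi\bar S\cdot D$ is symmetric up to $O_*(\mu^3)$, and its commutator with $m(D)$ is $O(\delta^{50}\mu^2)$ relative to $m$.

The error of the parametrix consists of:
\begin{itemize}
\item the terms $D\cZ(u_0)$ and $D_u\mathcal R$, and the effect of replacing $u$ by $u_0$;
\item the commutators $[\chi_j,\bar S\cdot D]=O_*(\mu^{23/10})$;
\item the cubic Taylor remainder of $\omega$ on the support of $\chi_1$, which is $O(\mu^{21/10})$;
\item the difference $\bar S\cdot D-\mu^2\one W$ on that support, controlled by Lemma \ref{guide}. The coefficients have spectrum in $|\xi|\le\kappa$, so their $L^\infty$ norms suffice for $\|\cdot\|_m$ too.
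\end{itemize}
The operator norms of these errors have time integral $O_*(\mu^{1/10})$. The lemma follows from Lemma \ref{env} by a Neumann series, with the weights $w^{\pm1}$ for $(i)$.
\end{proof}

\subsection{Proof of Proposition \ref{amp}}\label{s:amp}
\emph{Construction and proof of $(i)$.} By \eqref{nls}, \eqref{W}, \eqref{schur} and Lemma \ref{guide}, $u_0$ solves \eqref{red} with an error $O_*(\mu^{1/10})$ in $L^1(I,\|\cdot\|_m)$. The second derivative of the right-hand side of \eqref{red} is $O_*(\mu^2)$, and $|I|\lap\mu^{-2}$. By Lemma \ref{linred} $(ii)$ and the contraction principle, there is a solution of \eqref{red} on $I$ with
$$\|u-u_0\|_m+|p|\lap\mu^{1/10},\qquad\tilde u(t_-)=\iota(A+pb^+)(t_-).$$
Let $\bar U$ be given by \eqref{ansatz}. Consider the linearized solutions whose values, in the variable $\tilde u$, are $\iota b^+$ at $t_-$ and $\iota b^-$ at $\tau_1$. Let $v^\pm$ be their images under the differential of \eqref{ansatz} followed by $\cT_{\bar U}$. This map preserves $\{\cdot,\cdot\}$, so we may normalize $v^-$ by a factor $1+O_*(\mu^{1/10})$.

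The terms discarded by $\Pi$ are negligible, thanks to the weight $|\xi|^M$. By \eqref{wiener}, \eqref{sizes} and the equations, the derivatives of $\fc(\bar U)$ of any fixed order are $O(\mu^{1/5})$ in $L^\infty$. Those of $\bar U$ and $w^{\mp1}v^\pm$ are $O(\mu^{-10})$ in $L^2$. The three prescribed data are negligible for $|x|\ge\lambda/2$. We make them vanish for $|x|\ge\lambda$ by subtracting negligible time-independent functions.

Let $\frac32\le s\le2$. By \eqref{gam0}, the guide contributes $O_*(\mu^{9/4-9/5})$ to
$$\|\bar\eta\|_{\dot H^{s+1/2}}+\|\bar\psi\|_{\dot H^{s+1}}+\|(\bar V,\bar B)\|_{\dot H^s},$$
and $\tilde u$ contributes $O(\delta)$. Rescaling multiplies this quantity by $\lambda^{s-3/2}$. The $L^2$ norms of $\bar\eta$, $\bar\psi$ and $(\bar V,\bar B)$ become $O(\lambda^{-2}\mu^{-2})$, $O(\lambda^{-5/2}\mu^{-5})$ and $O(\lambda^{-3/2}\mu^{-2})$. Since $\lambda\ge\mu^{-4}$ and $\delta=o(\lambda^{-2\sigma})$, this proves $(i)$.

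\smallskip
\emph{Proof of $(ii)$.} We argue by duality, at frequency one. Let $t\in[t',t'']$, and let $g$ have norm $1$ in $H^{S_0}\times H^{S_0}$. Transport $g$ to the variable $u$, apply $\Pi$, use the backward form of Lemma \ref{linred} $(ii)$ in $H^{S_0}$, and transport back. We obtain $z^*$ on $[t_-,t]$ and $p\in\xR$ such that
\begin{gather*}
|p|+\sup\|z^*\|_{H^3}\le\mu^{-10},\\
\|z^*(t)-g-p\,w(t)v^-(t)\|+\int\|(\partial_t-\cL_{\bar U})z^*\|\lesssim\mu^{-20}\delta^{S_0}.
\end{gather*}
Fix $S_0=\lceil30/\epsilon\rceil$. If $C_0$ is large, the second bound remains $O(\mu^5)$ with $\cL_\fc$ in place of $\cL_{\bar U}$. Integrating the derivative of $\{z,z^*\}$ over $[t',t]$ gives
$$\|z(t)\|_{H^{-S_0}}\lesssim\mu^{-10}\Big(\|z(t')\|+\int\|f\|+w|\{z,v^-\}|(t)\Big)+\mu^5\sup\|z\| .$$
Since $|I|\le\mu^{-3}$, Lemma \ref{HF} allows us to absorb the last term. Rescaling only costs a fixed power of $\lambda$.

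\smallskip
\emph{Proof of $(iii)$.} Let $\|\varphi\|_{C^2}=1$, and regard $\varphi$ as a function on $I$. Then $|\varphi'|\le\mu^2$, $|\varphi''|\le\mu^4$ and $\int|\varphi'|\,dt\le1$. We solve, up to a negligible error,
\begin{equation}\label{fric}
(\partial_t-\cL_{\bar U})z=\varphi'\cdot(0,\bar\psi),\qquad z(t_-)=p\,v^+(t_-),\qquad\|z\|\le\lambda^C,
\end{equation}
and compute $p$ in two ways.

In the coordinates $(\gamma,u)$, the vector $(0,\bar\psi)$ is $\mez(\gamma-\bar\gamma,u-\bar u)+O_*(\mu^{1/10})$. So we must solve the linearization of \eqref{gam} and \eqref{red} with $\varphi'$ times this vector as a source. The contributions of $\overline{\gamma^0}$ and $\bar u_0$ oscillate, and are $O_*(\mu)$ after an integration by parts in time. The variation of $\gamma$, with zero data at $t_-$, is therefore $\mez\varphi\gamma+O_*(\mu)$ in $\cF L^1$. It changes $\bar S$ by $\varphi\bar S+O_*(\mu^3)$.

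Write the variation of $u$ as $\mez\varphi u_0+v$. Then $v$ solves the linearization of \eqref{red} with the source $-i\mu^2\varphi\,\iota\big((\one W_\delta+|A|^2)A\big)$, up to $O_*(\mu^{1/10})$ in $L^1_t$. Lemma \ref{linred} $(ii)$ now solves \eqref{fric}, with
$$p=-2\int\varphi\,\nu^-d\tau+O_*(\mu^{1/10}).$$

On the other hand, the kinetic energy is quadratic in $\psi$. Hence, up to negligible errors,
$$\frac d{dt}\int\bar\psi\,(v^-)^\eta dx=D\mathcal E(\bar U)\cT_{\bar U}^{-1}v^--2F^-.$$
The first term on the right is conserved, so it is $O(\lambda^{C-K})$, as is $v^-(t_+)$. Pairing \eqref{fric} with $v^-$ thus gives $p=2\int\varphi F^-dt+O(\lambda^{C-K})$. We conclude that
$$\int\varphi F^-dt=-\int\varphi\,\nu^-d\tau+O_*(\mu^{1/10}).$$
Since $\varphi$ varies by $O(\delta|\log\delta|)$ on $[0,\tau_1]$, Lemma \ref{env} $(iii)$ gives the claim for $F^-$. For $F^+$ we solve \eqref{fric} backwards from $t_+$ and pair with $\lambda^{-K}v^+$. This completes the proof of Proposition \ref{amp}.\qed

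\subsection{Superposition of amplifiers}
We return to the original variables. Choose $N_1$ large, then $N_2\gg N_1$, then $\lambda_1$ large. Constants $C$ in exponents do not depend on these choices. Set
$$\lambda_{n+1}=\lambda_n^{N_1},\qquad R_n=\lambda_n^{N_2},\qquad R_0=R_1^{1/N_1},\qquad K=8N_1N_2,\qquad r=100K .$$
Thus $\lambda_{n+1}^C$ is an arbitrarily small power of $R_n$, and $R_n^C$ is an arbitrarily small power of $R_{n+1}$.

Let $\bar U_n,v_n^\pm,w_n,F_n^\pm,J_n^\pm$ be given by Proposition \ref{amp} with the parameters $K$, $5r$, $t_n$, $\lambda_n$, translated in space to the point $x_n=R_ne_1$. Note that $w_n(1)=R_{n+1}^8$. Put $g_n=\cT_{\bar U_n}^{-1}v_n^+(0)$.

The times $t_n$ are chosen as follows, starting from $t_1=\mez$. Apply Proposition \ref{amp} $(iii)$ to $F_n^-$, with $\varphi$ the second derivative of a bump of width $\lambda_n^{-\sigma/4}$ and $\varphi(t_n)=1$. We find $t_{n+1}$ within $\lambda_n^{-\sigma/4}$ of $t_n$ such that $|\ddot F_n^-(t_{n+1})|\ge\lambda_n^{-C}$. Since $|\ddot F_n^-|\le\lambda_n^C/w_n$, we have
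\begin{equation}\label{times}
|\ddot F_n^-(t_{n+1})|\ge\lambda_n^{-C},\qquad w_n(t_{n+1})\le\lambda_n^C,\qquad\tfrac14<t_{n+1}<t_n .
\end{equation}

\begin{nota}
A function is \emph{$n$-regular} if its derivatives in $(t,x)$ of order at most $r$ are bounded by $\lambda_n^{Cr}$ in $L^\infty L^2$. By interpolation, if such a function is bounded by $\varepsilon\ge\lambda_n^{-r}$ in $H^{-1}$, its derivatives of bounded order are $O(\lambda_n^C\varepsilon)$ in $L^2$. For spatial derivatives this holds at each fixed time. We use this without further mention to recover lost derivatives.
\end{nota}

The exact solutions used at stage $n$ have data that are small in $Z^{3/2+\sigma}$ and of size $\lambda_n^{Cr}$ in $H^{4r}$. By Theorem \ref{ipt}, the conservation of energy and the equation, they exist on $[0,1]$ and are $n$-regular. This is our only use of \cite{IPT}. They depend continuously on their data by \cite{Ng}.

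If $U$ and $U+Z$ are $n$-regular and $U+Z$ is an exact solution, then $z=\cT_UZ$ satisfies
\begin{equation}\label{diff}
\|(\partial_t-\cL_U)z\|\le\lambda_n^C\big(\|\partial_tU-\cF(U)\|_{L^2}+\|z\|^2+\lambda_n^{-r}\big).
\end{equation}

\begin{lemm}\label{decay}
Let $R\le R_{n+1}$, and let $\varrho$ be a smooth version of $\min(\langle x-x_0\rangle,R)$. Let $U$ be $n$-regular, of size $\lambda_n^C$ in $L^2$, and solve \eqref{ww} up to $O(R^{-2})$. Suppose $U(0)$ is supported in $|x-x_0|\le\ell$, where $\ell\ge1$. Then
$$\|\varrho^{19/10}(U,B,\fc(U))\|_{L^2}\le(\lambda_n\ell)^C.$$
Let $v$ be $n$-regular and supported in the same disc at some time $t'$. Suppose that $\|v\|\le\varpi$ and $\|(\partial_t-\cL_U)v\|\le R^{-2}\varpi$, where $\varpi(t)\ge\lambda_n^{-r/2}$ does not decrease as $t$ moves away from $t'$. Then $\|\varrho^{19/10}v\|\le(\lambda_n\ell)^C\varpi$.
\end{lemm}
\begin{proof}
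We omit factors $(\lambda_n\ell)^C$. For $2\ell\le\rho\le R$, let $\chi(x,y)$ be a cutoff to the exterior of the ball of radius $\rho$ around $(x_0,0)$, independent of $y$ for $|y|\le1$. Up to the residual,
$$\frac d{dt}\Big(\int_\Omega\chi|\nabla\phi|^2+\int\chi\eta^2\Big)=-2\int_\Omega\partial_t\phi\,\nabla\phi\cdot\nabla\chi .$$
The harmonic functions $\phi$ and $\partial_t\phi$ have $L^2$ traces. By the nontangential maximal estimate \cite{Da}, their $L^2$ norms down to depth $C\rho$ are $O(\rho^{1/2})$. So the right-hand side is $O(\rho^{-1/2})$. By Caccioppoli's inequality, so is the initial value of the localized energy. Taking traces, we get $\varrho^{1/10}(\eta,V,B)\in L^2$, and hence the same for $a-1$.

For $0\le\beta<2$, Lemma \ref{far} $(i)$ shows that $G(\theta\eta)$, $0\le\theta\le1$, is bounded on Sobolev spaces with weight $\varrho^\beta$, with a loss of derivatives. The same is true of the flat linear flow for $|t|\le1$, whose symbols are entire functions of $|\xi|$. By \eqref{shape}, every nonlinear term in \eqref{ww}, and every term of $(\cL_U-\cL_0)v$, is obtained by applying such operators to a product in which one factor is $\eta$, $V$, $B$ or $a-1$. Thus each use of Duhamel's formula improves the weight by $\varrho^{1/10}$, until it reaches $\varrho^{19/10}$.
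\end{proof}

Call $U_0=0,U_1,\dots,U_n$ a \emph{chain} if each $U_m$ is an $m$-regular exact solution, $U_m(0)$ is supported in $|x|\le2R_m$, and
\begin{equation}\label{chain}
\|U_m-U_{m-1}-\bar U_m\|_{L^\infty L^2}\le R_m^{-1}.
\end{equation}
By Lemma \ref{decay}, $U_n$ decays away from the origin and $\bar U_{n+1}$ decays away from $x_{n+1}$. By \eqref{shape}, each interaction term contains a product of two functions decaying in these two ways. Hence, for $\mathcal G=\cF$, $B$ or $\fc$,
\begin{equation}\label{add}
\mathcal G(U_n+\bar U_{n+1})=\mathcal G(U_n)+\mathcal G(\bar U_{n+1})+O(R_{n+1}^{-9/5}),
\end{equation}
together with a bounded number of derivatives. For the same reason, adding one of the two pieces changes $\cL v$ by $O(R_{n+1}^{-9/5}\varpi)$ if $v$ is localized near the other piece as in Lemma \ref{decay}. In particular, for any chain,
\begin{equation}\label{cauchy}
\|U_m-U_{m-1}\|_{Z^{3/2+\sigma}}+\|a_m-a_{m-1}\|_{L^\infty}\le2\lambda_m^{-\sigma},
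\end{equation}
where the first difference is that of the quadruples $(\eta,\psi,V,B)$.

\begin{lemm}\label{multi}
Let $U_0,\dots,U_{n-1}$ be a chain, and let $U$ be $n$-regular with $\|U-U_{n-1}-\bar U_n\|_{L^\infty L^2}\le R_n^{-1}$.

$(i)$ $\|(\partial_t-\cL_U)v_m^-\|\le R_m^{-1/2}/w_m$ for $m\in\{n-1,n\}$, $m\ge1$.

$(ii)$ For $t'\le t$, the propagators of $\cL_U$ from $t'$ to $t$ and from $t$ to $t'$ have norm at most $\lambda_n^C\prod_{m\le n}w_m(t)/w_m(t')$.

$(iii)$ Let $\mathcal J\subset\{n-1,n\}$, and suppose $w_m(t'')\le\lambda_m^Cw_m(t')$ for all $m\le n$ not in $\mathcal J$. If $(\partial_t-\cL_U)z=f$ on $[t',t'']$, then
$$\sup\|z\|\le\lambda_n^C\Big(\|z(t')\|+\int\|f\|+\sum_{m\in\mathcal J}\sup w_m|\{z,v_m^-\}|\Big).$$
\end{lemm}
\begin{proof}
Part $(i)$ follows from \eqref{chain} and the remarks around \eqref{add}.

Take a partition of unity $\chi_1,\dots,\chi_n$ with $\chi_m$ supported in $R_m/4\le|x|\le R_{m+1}/2$. We drop the lower bound for $m=1$ and the upper bound for $m=n$. Let $\tilde\chi_m$ be a similar cutoff, supported in $R_m/16\le|x|\le\frac34R_{m+1}$ and equal to $1$ within distance $R_m/8$ of the support of $\chi_m$.

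By Lemma \ref{decay}, \eqref{chain} and \eqref{add}, the coefficients $\fc_m=\tilde\chi_m\fc(U)$ equal $\fc(\bar U_m)+O(R_m^{-2/3})$, with $C_0$ derivatives. So Proposition \ref{amp} $(ii)$ applies to $\fc_m$. For a solution $z$ of $\partial_tz=\cL_{\fc_m}z$, the derivative of $\{z,v_m^-\}$ is $O(R_m^{-1/2}\|z\|/w_m)$. Therefore the propagator of $\cL_{\fc_m}$ is bounded by $\lambda_m^Cw_m(t)/w_m(t')$.

If now $(\partial_t-\cL_U)z=f$, Lemma \ref{far} $(ii)$ gives, with no loss of derivatives,
$$(\partial_t-\cL_{\fc_m})(\chi_mz)=\chi_mf+O(R_m^{-1}\|z\|).$$
Moreover $\{\chi_mz,v_m^-\}=\{z,v_m^-\}+O(R_m^{-1}\|z\|/w_m)$. We apply to each $\chi_mz$ either the propagator bound or, for $m\in\mathcal J$ in case $(iii)$, Proposition \ref{amp} $(ii)$. The errors are absorbed because $\sum\lambda_m^CR_m^{-1}\ll1$. The backward bound in $(ii)$ follows by duality.
\end{proof}

\begin{lemm}\label{shoot}
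Any chain $U_0,\dots,U_n$ can be extended by a solution $U_{n+1}$ such that
$$\|U_{n+1}-U_n-\bar U_{n+1}\|_{L^\infty L^2}\le R_{n+1}^{-17/10}.$$
\end{lemm}
\begin{proof}
Write $\lambda=\lambda_{n+1}$, $R=R_{n+1}$, $\varepsilon=R^{-7/4}$ and $U^0=U_n+\bar U_{n+1}$. If $n=0$, we omit the index $n$ below and put $t_0=1$.

Let $U$ be the solution with data $U^0(0)+p_ng_n+p_{n+1}g_{n+1}$. Set $z=\cT_{U^0}(U-U^0)$ and $l_m=\{z,v_m^-\}$ for $m=n,n+1$. The linear map $p\mapsto l(0)$ is close to the identity, so we take $l(0)$ as the parameter. As long as $\|z\|\le2\varepsilon$, estimates \eqref{diff}, \eqref{add} and Lemma \ref{multi} $(i)$ give $w_m|\dot l_m|\le R_n^{-1/3}\varepsilon$.

Let $\chi_p(t)\in[0,1]$ be a continuous function of $\sup_{[0,t]}\|z\|$, equal to $1$ below $\varepsilon$ and to $0$ above $2\varepsilon$. The continuous map $l(0)\mapsto-\int_0^{t_n}\chi_p\dot l\,dt$ sends the square $\max|l_m(0)|\le R_n^{-1/3}\varepsilon$ into itself. By Brouwer's theorem it has a fixed point. For this parameter, and as long as $\|z\|\le\varepsilon$, we have $l(t)=-\int_t^{t_n}\chi_p\dot l$. Hence $w_m|l_m|\le R_n^{-1/3}\varepsilon$.

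By \eqref{times}, Lemma \ref{multi} $(iii)$ applies on $[0,t_n]$ with $\mathcal J=\{n,n+1\}$ and gives $\|z\|\le\varepsilon/2$. So this bound holds up to $t_n$. On $[t_n,1]$ the weights $w_n,w_{n+1}$ are constant and $\prod_{m<n}w_m\le R_n^9$. There Lemma \ref{multi} $(ii)$ and \eqref{diff} give $\|z\|\le R_n^{10}\varepsilon$.
\end{proof}

\subsection{From one amplifier to the next}
Let $n\ge1$, and let $U_{n+1}$ be given by Lemma \ref{shoot}. Write
$$\lambda=\lambda_{n+1},\qquad R=R_{n+1},\qquad\hat w=\lambda^{-K}w_{n+1}\le1,\qquad\theta_0=R^{-5}R_n^{-3}.$$
For $|\theta|\le\theta_0$, let $U^\theta$ be the solution with data $U_{n+1}(0)+\theta\lambda^{-K}g_{n+1}$.

\begin{lemm}\label{trans}
The difference $z^\theta=\cT_{U_{n+1}}(U^\theta-U_{n+1})$ satisfies
\begin{equation}\label{upper}
\|z^\theta\|\le\lambda^C\theta_0\hat w\,(1+R^{-3}w_n)\quad\text{on }[0,t_n].
\end{equation}
There is a number $\Lambda$, independent of $\theta$, with $|\Lambda|\ge\lambda^{-C}$ and
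\begin{equation}\label{lower}
\{z^\theta,v_n^-\}(t_n)=R^{-3}\big(\Lambda\theta+O(R_n^{-1/5}\theta_0)\big).
\end{equation}
\end{lemm}
\begin{proof}
We work on $[0,t_n]$, where $\prod_{m<n}w_m\le\lambda$.

\emph{Step 1: two localized linear solutions.} Consider the exact solution that equals $U_n+R^{-20}\cT_{U_n}^{-1}v_n^-$ at time $t_n$. Let $v^*$ be $R^{20}\cT_{U_n}$ applied to its difference with $U_n$. By \eqref{diff} and Lemma \ref{multi} $(i)$, $(ii)$,
$$\|v^*\|\le\lambda^C/w_n,\qquad\|(\partial_t-\cL_{U_n})v^*\|\le R^{-19}/w_n,\qquad\|v^*-v_n^-\|\le R_n^{-1/3}/w_n .$$
Let $v'$ be $v^*$ cut off to $|x|\le R^{9/10}$, and let $v$ be $\lambda^{-K}v_{n+1}^+$ cut off to $|x-x_{n+1}|\le R^{9/10}$. Put $\cL=\cL_{U_{n+1}}$. Lemmas \ref{decay} and \ref{shoot} give
\begin{equation}\label{res}
\|(\partial_t-\cL)v\|\le R^{-8/5}\hat w,\qquad\|(\partial_t-\cL)v'\|\le R^{-8/5}/w_n .
\end{equation}
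The $L^1$ norms of $v$ and $v'$ are at most $R_n^C\hat w$ and $R_n^C/w_n$. Also $v'(t_n)=v_n^-(t_n)$.

\emph{Step 2: their interaction.} The supports of $v$ and $v'$ are disjoint. So only the nonlocal term of $\cL$ contributes to $\{v,(\partial_t-\cL)v'\}$, and Lemma \ref{far} $(i)$ gives
\begin{equation}\label{inter}
\{v,(\partial_t-\cL)v'\}=\langle v^\psi,G(\eta)v'^\psi\rangle=-\frac{\mathsf m\,\mathsf m'+O(R_n^{-1})}{2\pi R^3}.
\end{equation}
Here $\mathsf m=\int(1-G(\eta)\eta)v^\psi dx$, and $\mathsf m'$ is defined likewise.

Put $\mathsf a=\int v^\eta$ and $\mathsf b=\int(v^\psi+Bv^\eta)$. From \eqref{res}, the equation $\partial_t\eta=B-V\cdot\nabla\eta$ and the identity $G(\eta)B=-\cn V$, we obtain, up to $O(R^{-1/2})$,
$$\mathsf m=\mathsf b-\frac d{dt}\int\eta\,v^\eta dx,\qquad\dot{\mathsf a}=0,\qquad\dot{\mathsf b}=-\mathsf a .$$
To integrate the residual in $x$, we used Cauchy--Schwarz on the disc of radius $2R^{9/10}$ and the kernel bound outside it. The same identities hold for $v'$. Now $\mathsf a$ and $\mathsf b$ are $O(R^{-7})$ at time $0$ for $v$, and at time $t_n$ for $v'$. Therefore
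$$\mathsf m=-\dot F_{n+1}^++O(R_n^{-1/4}),\qquad\mathsf m'=-\dot F_n^-+O(R_n^{-1/4}).$$
In particular both are $O(\lambda^C)$.

The function $F_{n+1}^+$ is $O(R^{-7})$ on $[0,\frac18]$, and $F_n^-$ is $O(R^{-7})$ on $[t_n,1]$, with their derivatives. We integrate by parts and apply Proposition \ref{amp} $(iii)$ to $F_{n+1}^+$, with $\varphi$ equal to $\ddot F_n^-$ cut off near $0$ and $1$. This gives
$$-\int_0^{t_n}\mathsf m\,\mathsf m'dt=J_{n+1}^+\big(\ddot F_n^-(t_{n+1})+O(\lambda^{-\sigma}\lambda_n^C)\big)+O(R_n^{-1/5}).$$
Call the left-hand side $2\pi\Lambda$. By \eqref{times} and the choice of $N_1,N_2$, we have $|\Lambda|\ge\lambda^{-C}$.

\emph{Step 3: the nonlinear difference.} Assume \eqref{upper}, with $R_n$ in place of $\lambda^C$, up to some time. Since $w_n\le R^8$, estimate \eqref{diff} gives
$$\|(\partial_t-\cL)z^\theta\|\le\lambda^CR_n^2\theta_0^2R^2\,\hat ww_n=\lambda^CR_n^{-1}R^{-3}\theta_0\,\hat ww_n .$$
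By \eqref{res} and Lemma \ref{multi} $(ii)$, $\|z^\theta-\theta v\|\le\lambda^CR^{-8/5}\theta_0\hat ww_n$. The product of this with the residual of $v'$ is $O(\lambda^CR^{-16/5}\theta_0)$. So \eqref{inter} yields
$$\frac d{dt}\{z^\theta,v'\}=-\frac{\theta\,\mathsf m\,\mathsf m'}{2\pi R^3}+O(R_n^{-1/2}R^{-3}\theta_0),\qquad\{z^\theta,v'\}(0)=0 .$$

On $[0,t_{n+1}]$ we have $w_n\le\lambda$, and \eqref{upper} follows from the bound on $z^\theta-\theta v$. After $t_{n+1}$ we have $\hat w=1$, and we apply Lemma \ref{multi} $(iii)$ with $\mathcal J=\{n\}$. There $v_n^-$ may be replaced by $v'$, since $w_n\|v'-v_n^-\|\le2R_n^{-1/3}$. As $|\{z^\theta,v'\}|\le\lambda^CR^{-3}\theta_0$, we obtain \eqref{upper} again. This closes the bootstrap, and integration up to $t_n$ gives \eqref{lower}.
\end{proof}

\subsection{Concluding the proof}
Let $(U_n)$ be the infinite chain obtained by iterating Lemma \ref{shoot}. We construct a second chain $(\widetilde U_n)$ such that
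\begin{equation}\label{ind}
\|\widetilde U_n-U_n\|_{L^2}\le R_n^{-4}\lambda_n^{-K}w_n\quad\text{on }[0,t_n].
\end{equation}

Let $\widetilde U_1$ have the data $U_1(0)+R_1^{-5}\lambda_1^{-K}g_1$. Lemma \ref{multi} $(ii)$ and \eqref{diff} give \eqref{ind} on all of $[0,1]$, with $\lambda_1^CR_1^{-5}$ in place of $R_1^{-4}$. By Lemma \ref{multi} $(i)$, the pairing of $\cT_{U_1}(\widetilde U_1-U_1)$ with $v_1^-$ stays equal to $R_1^{-5}\lambda_1^{-K}(1+o(1))$. Hence
\begin{equation}\label{sep}
\|(\widetilde U_1-U_1)(\tfrac12)\|_{L^2}\ge R_1^{-6}.
\end{equation}

Suppose that $\widetilde U_n$ is constructed, and keep the notation of Lemma \ref{trans}. Put $\widetilde U^0=\widetilde U_n+\bar U_{n+1}$ and $z=\cT_{\widetilde U^0}(U^\theta-\widetilde U^0)$. By \eqref{ind} and Lemma \ref{shoot}, $z=z^\theta+O(\lambda^CR_n^{-4})$ on $[0,t_n]$. Since $\|v_n^-(t_n)\|\le\lambda^CR^{-8}$, formula \eqref{lower} gives
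$$R^8\{z,v_n^-\}(t_n)=R_n^{-3}\big(\Lambda\,\theta/\theta_0+O(R_n^{-1/5})\big).$$
This has opposite signs at $\theta=\pm\theta_0$. We choose $\theta$ so that it vanishes, and set $\widetilde U_{n+1}=U^\theta$. Then \eqref{ind} at rank $n+1$ follows from \eqref{upper} and \eqref{times}.

It remains to check \eqref{chain} for $\widetilde U_{n+1}$.
\begin{itemize}
\item On $[0,t_{n+1}]$, Lemma \ref{shoot}, \eqref{upper} and \eqref{ind} give $\|z\|\le R^{-8/5}$.
\item On $[t_{n+1},t_n]$, the same estimates give $\|z\|\le R_n^{-1}$. By \eqref{diff}, \eqref{add} and Lemma \ref{multi} $(i)$ for the second chain,
$$w_n\Big|\frac d{dt}\{z,v_n^-\}\Big|\le\lambda^CR^{-9/5}+2R_n^{-1/2}\|z\| .$$
We integrate backwards from $t_n$, where $\{z,v_n^-\}$ vanishes. Lemma \ref{multi} $(iii)$ with $\mathcal J=\{n\}$ then gives $\|z\|\le\lambda^CR^{-8/5}$.
\item On $[t_n,1]$, Lemma \ref{multi} $(ii)$ and \eqref{diff} give $\|z\|\le R_n^{10}R^{-8/5}$.
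\end{itemize}
This proves \eqref{chain} and completes the induction.

By \eqref{cauchy}, both chains converge in $C^0([0,1],Z^{3/2+\sigma})$. The limits $U$ and $\widetilde U$ solve \eqref{ww}, have norm $O(\lambda_1^{-\sigma})$, and satisfy $a\ge\mez$. By \eqref{chain} and Lemma \ref{decay}, the convergence also holds in $C^2$ on compact sets. By \eqref{ind}, $U(0)=\widetilde U(0)$. By \eqref{chain} and \eqref{sep},
$$\|(\widetilde U-U)(\tfrac12)\|_{L^2}\ge R_1^{-6}-2\sum_{m\ge2}R_m^{-1}>0 .$$
Let $t^*<\mez$ be the largest time such that $U=\widetilde U$ on $[0,t^*]$. For $\lambda_1$ large, the solutions $U(t^*+\cdot)$ and $\widetilde U(t^*+\cdot)$ have all the properties stated in Theorem \ref{main}.\qed

\end{document}
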